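# Amenable groups are good

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every amenable group is good in the sense of Freedman and Quinn. Hence the disc embedding theorem, four-dimensional topological surgery and the five-dimensional topological $s$-cobordism theorem hold for all amenable fundamental groups. The proof uses grope splitting to reduce the problem to a local orientation problem on trivalent trees, which we solve with one Følner set and an augmenting path argument.

## 1. Introduction

The classification theory of topological 4-manifolds rests on the disc embedding theorem, which requires the fundamental group to satisfy the following condition.

**Definition** ([FT], [PRT, Definition 3.2]). A group $\Gamma$ is *good* if the following holds. Let $N$ be the four-dimensional thickening of a disc-like capped grope of height $3/2$, and let $\varphi\colon\pi_1N\to\Gamma$ be a homomorphism. Then $N$ contains an immersed disc whose framed boundary is the attaching region of $N$ and whose double point loops lie in $\ker\varphi$.

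### Previous results

Freedman proved the disc embedding theorem for the trivial group [F1], and then for elementary amenable groups [F2, FQ]. Freedman–Teichner [FT] and Krushkal–Quinn [KQ] proved that groups of subexponential growth are good. It follows that all groups in the class $\mathcal{SG}$ are good, where $\mathcal{SG}$ is generated by the groups of subexponential growth under subgroups, quotients, extensions and direct limits.

Recently Krushkal [K2] proved that groups of finite *collision rank* are good. This gave the first good groups outside $\mathcal{SG}$, namely the derived topological full groups of certain Sturmian subshifts. These groups are not finitely presented, so they are not fundamental groups of compact manifolds. Krushkal raises the question of finding finitely presented examples.

In the other direction, Freedman conjectured that nonabelian free groups are not good, and a recent preprint [O] presents a proof. We do not use that result.

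Freedman, Guth and Murphy [FGM] considered smooth five-dimensional $s$-cobordisms with amenable fundamental group. They showed that the number of $S^2\times S^2$ stabilizations needed to trivialize a finite cover is sublinear in the degree. They wrote: "It is tempting to guess that good groups can be extended to all amenable groups, but this is not presently known." We prove that the guess is correct.

### New results

**Theorem A.** *Every amenable group is good.*

Theorem A follows from a statement about arbitrary groups.

**Theorem B.** *Let $N$ be the thickening of a disc-like capped grope of height $3/2$, and let $A\subset\pi_1N$ consist of its double point loops and their inverses. Let $\varphi\colon\pi_1N\to\Gamma$ be a homomorphism. Suppose that some nonempty finite set $F\subset\Gamma$ satisfies*

$$|F\cap F\varphi(a)|>\tfrac23|F|\qquad\text{for all }a\in A.\tag{1}$$

*Then $N$ contains a smoothly immersed disc whose framed boundary is the attaching region and whose double point loops lie in $\ker\varphi$. Each of these loops is a word of length at most $2|F|$ in $A$.*

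If $\Gamma$ is amenable, Følner's criterion [Fø] supplies such an $F$. So Theorem B implies Theorem A.

The following statements are known for good groups: see [FQ, 5.1A] and [PRT, Theorem A] for the first, and [FQ, 7.1A and 11.3A] for the other two.

**Corollary C.**

1. *Let $M$ be a connected topological 4-manifold with amenable fundamental group. Let $f_1,\dots,f_n$ be properly immersed discs with disjoint embedded boundaries. Suppose there are framed immersed spheres $g_1,\dots,g_n$ with $\lambda(f_i,g_j)=\delta_{ij}$ and $\lambda(g_i,g_j)=0=\mu(g_i)$. Then the framed boundaries of the $f_i$ bound disjoint locally flat embedded discs.*
2. *A compact five-dimensional topological $s$-cobordism with amenable fundamental group, which is a product over the boundary, is homeomorphic to a product.*
3. *Let $(X,\partial X)$ be a finite four-dimensional Poincaré pair with $\pi_1X$ amenable. Let $(M,\partial M)\to(X,\partial X)$ be a degree one normal map which is a homotopy equivalence on the boundary. If its surgery obstruction vanishes, it is topologically normally bordant, rel boundary, to a homotopy equivalence.*

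In particular, the $s$-cobordisms in [FGM, Theorem 1.1] are topological products, with no stabilization and no passage to a cover.

Theorem A gives finitely presented good groups outside $\mathcal{SG}$. For example, the Basilica group is amenable [BV] and lies outside $\mathcal{SG}$ [GZ]. It has a finitely presented ascending HNN extension, which has the same two properties [BV]. Theorem A also applies to the topological full group of every minimal homeomorphism of the Cantor set, by [JM].

In Section 6 we show that groups of finite collision rank are amenable. So Theorem A contains all the positive results listed above.

### The idea

After splitting, a grope of height $3/2$ consists of branches with three caps each. Up to any prescribed distance, the pattern of intersections seen from a branch is a trivalent tree with edges labelled by group elements. If the labels along a path multiply to $1$, the branches on that path can be removed at the cost of double points with trivial label. These ideas are due to Krushkal and Quinn [K1, KQ]. Subexponential growth forces such a path near every vertex. In an amenable group the tree may contain no such path at all.

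There is a second way to remove a branch: surger it along one cap, provided that the branches meeting this cap discard the caps that meet it. To do this everywhere, each vertex of the tree must select an edge, and no edge may be selected from both ends. The selection must depend only on a bounded neighbourhood. This is the *sinkless orientation* problem of distributed computing, which has no bounded-radius solution in general [B+].

We show that a Følner set gives a solution at all vertices near which the tree maps injectively to $\Gamma$. Augmenting paths then make the remaining vertices sparse. Each of them lies near a path with trivial product, and sparseness makes these paths disjoint.

Using amenability to find directions in trees goes back to work such as Adams's [Ad]. A comparison of the three directions at a vertex, similar to the one in Lemma 2.2, is used for amenable groupoids by Elek and Timár [ET]. Augmenting paths are the classical device of matching theory.

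## 2. A local rule on trivalent trees

This section is purely combinatorial. Let $\mathbb F$ be a finitely generated free group, and let $A$ consist of a basis and its inverses. Fix a homomorphism $\varphi\colon\mathbb F\to\Gamma$ and a nonempty finite set $F\subset\Gamma$ satisfying (1). Put $m=|F|$, and fix total orders on $A$ and $F$.

The Cayley tree of $\mathbb F$ has edges $\{x,xa\}$, for $a\in A$. By a *trivalent tree* we mean a nonempty connected set $T\subset\mathbb F$ in which every vertex has exactly three neighbours. For $x\in T$, write

$$B_r(T,x)=\{y\in T:|x^{-1}y|\le r\}.$$

Consider a function $f(T,x)$ defined for all trivalent trees $T$ and all $x\in T$. It is *$r$-local* if it depends only on the set $x^{-1}B_r(T,x)$. It is *local* if it is $r$-local for some $r$. A function is again local if it is computed from the values of local functions at vertices within a bounded distance of $x$, together with the positions of those vertices relative to $x$.

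A *pointing* of $T$ is a choice in which each vertex points to at most one of its neighbours, and **no two vertices point to each other**. A vertex that points nowhere is a *sink*. A *local pointing* is a choice of pointing on every $T$ such that the following data form a local function: whether $x$ is a sink and, if it is not, the letter $a$ for which $x$ points to $xa$.

A *null path* in $T$ is an oriented geodesic $x_0,\dots,x_k$ with $k\ge1$ and $\varphi(x_0)=\varphi(x_k)$. Its *word* is $w=a_1\cdots a_k$, where $a_i=x_{i-1}^{-1}x_i$. This word is reduced, and $\varphi(w)=1$.

**Proposition 2.1.** *In every trivalent tree $T$ one can choose*

- *a family of pairwise vertex-disjoint null paths of length at most $2m$, and*
- *a pointing whose sinks are exactly the vertices of these paths,*

*in such a way that the following function is local:*

$$\rho(T,x)=\begin{cases}a&\text{if }x\text{ points to }xa,\\ (w,i)&\text{if }x\text{ is the vertex }x_i\text{ of a chosen path with word }w.\end{cases}$$

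We call $\rho(T,x)$ the *role* of $x$. The proof uses two lemmas. Call $x\in T$ *regular* if $\varphi$ is injective on $B_m(T,x)$.

**Lemma 2.2.** *There is a local pointing in which no regular vertex is a sink.*

*Proof.* Let $x$ be regular. There are exactly $m$ elements $\gamma\in\Gamma$ with $\varphi(x)\in\gamma F$. For each of them, let $C(x,\gamma)$ be the connected component of $x$ in $T\cap\varphi^{-1}(\gamma F)$.

This component has at most $m$ vertices. Otherwise it would contain a connected set of $m+1$ vertices including $x$. That set would lie in $B_m(T,x)$, and so would map injectively into the $m$-element set $\gamma F$.

Hence $C(x,\gamma)\subset B_m(T,x)$, and $\varphi$ is injective on $C(x,\gamma)$. Define its *root* to be the unique vertex $z$ for which $\gamma^{-1}\varphi(z)\in F$ is least. The root depends only on $\gamma$ and on the component.

For a neighbour $y$ of $x$, let $\theta(x,y)$ be the number of these $\gamma$ for which the geodesic from $x$ to the root of $C(x,\gamma)$ begins with the edge from $x$ to $y$. Then

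$$\sum_y\theta(x,y)\le m.\tag{2}$$

Suppose that $x$ and its neighbour $y=xa$ are both regular. The number of $\gamma$ such that $\gamma F$ contains both $\varphi(x)$ and $\varphi(y)$ is $|F\cap F\varphi(a)^{-1}|$. For each such $\gamma$ we have $C(x,\gamma)=C(y,\gamma)$. The common root lies on one side of the edge $\{x,y\}$, so $\gamma$ is counted in one of $\theta(x,y)$ and $\theta(y,x)$. By (1),

$$\theta(x,y)+\theta(y,x)>\tfrac23m.\tag{3}$$

Let each regular vertex $x$ point to the neighbour $xa$ that minimizes $\theta(x,xa)$, breaking ties by the order on $A$. Let all other vertices be sinks. By (2) the minimum is at most $m/3$. So by (3) no two vertices point to each other.

The choice at $x$ uses only $B_m(T,x)$. Translating by $g\in\mathbb F$ replaces $\gamma$ by $\varphi(g)\gamma$ and preserves all the counts. So the pointing is $m$-local. ∎

Following the arrows of a pointing never backtracks, so it traces a geodesic. Say that $y$ *drains to* the sink $x$ if following the arrows from $y$ leads to $x$. We include the case $y=x$. A vertex drains to at most one sink.

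The next lemma does not involve $\Gamma$.

**Lemma 2.3.** *Given a local pointing $P_0$ and an integer $R\ge1$, there is a local pointing $P$ with the following properties. Every sink $x$ of $P$ is a sink of $P_0$, and every vertex of $B_R(T,x)$ drains to $x$.*

*Proof.* List the nonempty reduced words of length at most $R$ as $w_1,\dots,w_J$, in order of nondecreasing length. We construct local pointings $P_1,\dots,P_J$, with decreasing sets of sinks, such that:

$(*_j)$ If $x$ is a sink of $P_j$, $i\le j$ and $xw_i\in T$, then $xw_i$ drains to $x$ in $P_j$.

Then $P=P_J$ proves the lemma.

Suppose $P_{j-1}$ has been constructed. Write $w_j=ua$, where $a$ is the last letter. If $x$ is a sink of $P_{j-1}$ and $xua\in T$, then $xu\in T$. Moreover $xu$ drains to $x$, either because $u$ is empty or by $(*_{j-1})$.

Call a sink $x$ *active* if $xua\in T$ and $xua$ does not point to $xu$. For every active $x$, simultaneously, make each vertex of the geodesic $[x,xu]$ point to the next vertex in the direction of $xua$. Leave all other arrows alone. The vertices of $[x,xu]$ drained to $x$, so these geodesics are pairwise disjoint and the instruction is unambiguous. Call the result $P_j$.

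We check that $P_j$ is a pointing. Suppose $y$ and $z$ now point to each other. At least one of them was changed, say $y\in[x,xu]$. If $y\ne xu$, then $z$ is the next vertex of $[x,xu]$, and $z$ points away from $y$. Therefore $y=xu$ and $z=ya$. Since $x$ is active, $z$ did not point to $y$ before, so $z$ was also changed. The same argument applied to $z$ gives $y=za$. Thus $a^2=1$, which is impossible in a free group.

The sinks of $P_j$ are the sinks of $P_{j-1}$ that are not active. Let $x$ be one of them. No vertex that drained to $x$ was changed, so all such vertices still drain to $x$. If $xua\in T$, then $xua$ pointed to $xu$, so it is one of these vertices. This proves $(*_j)$.

Finally, the new arrow at $y$ is determined by the restrictions of $T$ and $P_{j-1}$ to the ball of radius $R$ about $y$, in a translation-invariant way. So $P_j$ is local. ∎

*Proof of Proposition 2.1.* Apply Lemma 2.3, with $R=m$, to the pointing of Lemma 2.2. The balls $B_m(T,x)$ about the remaining sinks are pairwise disjoint, because they drain to different sinks.

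No remaining sink $x$ is regular. So there are distinct $y,z\in B_m(T,x)$ with $\varphi(y)=\varphi(z)$. Choose them so that $(x^{-1}y,x^{-1}z)$ comes first in a fixed ordering of pairs of words of length at most $m$. Let $Q_x$ be the geodesic from $y$ to $z$. It is a null path of length at most $2m$, and it lies in $B_m(T,x)$. Hence the paths $Q_x$ are pairwise disjoint.

Erase the arrows issuing from the vertices of $Q_x$. If $x\notin Q_x$, take the shortest path from $x$ to $Q_x$, and make each of its vertices except the last point to the next one. All these changes occur in $B_m(T,x)$.

Each new arrow ends either on $Q_x$ or at a vertex that points onward. So the result is a pointing. Its sinks are exactly the vertices of the paths $Q_x$. The choices were made from local data at bounded distance, so $\rho$ is local. ∎

## 3. Gropes

We recall the standard constructions that we need. References are [FQ, Chapter 2] and [KQ, §§1–2].

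A disc-like capped grope of height $3/2$ has an oriented *base* surface with one boundary circle and a symplectic basis of curves $\alpha_i,\beta_i$. A disc, called a *cap*, is attached to each $\alpha_i$. A *second-stage* surface is attached to each $\beta_i$, and caps are attached to a symplectic basis of that surface. The two subgropes attached to a symplectic pair of curves are *dual*. The dual pair attached to $\alpha_i,\beta_i$ is a *branch*.

The resulting abstract 2-complex is simply connected, and it has a standard untwisted four-dimensional thickening. The manifold $N$ in Theorem B is obtained from this thickening by plumbings among the caps, including self-plumbings. Thus $\mathbb F=\pi_1N$ is free, with one generator for each double point. We put the base point on the attaching circle.

We will construct other framed disc-like capped gropes immersed in $N$, all with the same attaching region. These include capped surfaces and, finally, a disc. Their only singularities are transverse double points away from the attaching curves. Such a grope is *proper* if all its double points are between caps.

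A double point has two preimages $p,\bar p$ in the abstract complex. We call them *sheets*, and call each the *mate* of the other. We use the same word for small discs about these points. The *label* $\ell(p)\in\mathbb F$ is the class of the loop that runs in the abstract complex from the base point to $p$, and returns from $\bar p$. It is well defined because the complex is simply connected, and

$$\ell(\bar p)=\ell(p)^{-1}.$$

For the original grope the labels form the set $A$, and each element of $A$ labels exactly one sheet. For an immersed disc the labels are its double point loops.

We use three operations. Each produces a correctly framed grope with the same attaching region.

**Contraction** [KQ, 1.2 and 2.1]. Let $H,H'$ be dual subgropes. To *contract across* $H$, discard $H'$, cut the underlying surface along the attaching curve of $H$, and glue in two parallel copies of $H$.

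If the second stage of a branch has genus one, the branch has three caps. By contracting once or repeatedly, we can *contract the branch across* any one of these caps. This removes the branch, discards its other two caps, and puts two or four parallel copies of the chosen cap into the base.

**Splitting** [K1, Lemma 4], [KQ, 2.3]. Let $C$ be a cap or a second-stage surface. Tubing the surface below $C$ along a separating arc in $C$ divides $C$ into two pieces. The dual subgrope is replaced by two parallel copies, one dual to each piece. For a cap, the arc can realize any partition of its sheets into two sets. For a second-stage surface, it can realize any partition of its dual pairs of caps.

Contraction and splitting produce an embedded complex inside the simply connected thickening of the old abstract complex. Their effect on double points is therefore as follows.

> If mates $p,\bar p$ are replaced by $j$ and $j'$ parallel copies, their double point is replaced by $jj'$ double points with the same labels. A discarded sheet has zero copies. There are no other double points.

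**Contraction with pushoff** [FQ, 2.3]. Let $c,c'$ be dual caps which are embedded and have disjoint interiors. Let $p_1,\dots,p_s$ be the mates of the sheets on $c$, and let $q_1,\dots,q_t$ be the mates of the sheets on $c'$. In a small neighbourhood of $c\cup c'$, one can contract this pair of caps and push the other sheets off the result, with the following effect.

> The double points on $c\cup c'$ disappear. For each pair $(i,j)$, two double points appear between the sheets $p_i$ and $q_j$. Their label on the $p_i$ side is $\ell(p_i)\ell(q_j)^{-1}$. No other double point or label changes.

It matters that no intersections arise among the $p_i$ or among the $q_j$, so we recall the reason. Contract across $c'$. Each $q_j$ now meets the contracted surface in two points. These points are paired by a framed embedded Whitney disc, consisting of a parallel copy of $c$ and a strip between the two copies of $c'$. For different $j$, use disjoint strips and disjoint copies of $c$. The Whitney move adds two parallel copies of this disc to $q_j$, and each copy meets each $p_i$ once. The new double point loop passes from $\bar p_i$ to $\bar q_j$ along $c\cup c'$, which gives the stated label.

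## 4. From gropes to trees

This section is a version of "splitting to distance $n$" from [KQ]. We prove it in the form we need.

Call a proper grope of height $3/2$ in $N$ *trivalent* if:

- every second-stage surface has genus one, so that each branch has three caps;
- every cap contains at least one sheet;
- all labels lie in $A$, and no label occurs on two different caps of the same branch.

We allow a grope with no branches, which is an embedded disc.

**Lemma 4.1.** *$N$ contains a trivalent grope.*

*Proof.* Start with the original grope. Contract across any second-stage surfaces of genus zero, and split the others into pieces of genus one. The three caps of each branch are now copies of three different original caps, so they have no labels in common. If some cap contains no sheet, contract its branch across it. This removes a branch and creates no double points. Repeat until no such cap remains. ∎

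Let $c$ be a cap of a branch $v$ of a trivalent grope, and partition the sheets on $c$ into two nonempty sets. Split $c$ accordingly. If $c$ is attached to the second stage, that surface now has genus two, and we split it into two pieces of genus one. In either case $v$ is replaced by two branches. Each has one piece of $c$ and a parallel copy of each of the other two caps.

We call this a *branch splitting*. The result is again trivalent. Every new branch, cap and sheet descends from an old one, compatibly with incidence, mates and labels.

**Lemma 4.2.** *Colour the sheets of a trivalent grope arbitrarily, and let descendants inherit colours. After finitely many branch splittings, the sheets on any one cap all have the same colour.*

*Proof.* Define the weight of a branch to be the product, over its three caps, of the number of colours on the cap. Every weight is at least $1$.

If a cap has more than one colour, partition its set of colours into two nonempty parts, and perform the corresponding branch splitting. Every other cap, and every copy of another cap, keeps its set of colours. So the sum of the weights is unchanged, while the number of branches increases by one. The number of branches is at most the sum of the weights, so the process stops. ∎

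An *$n$-typing* of a trivalent grope assigns to each branch $v$ a trivalent tree $T_v\subset\mathbb F$ containing $1$, subject to two conditions.

**(T1)** All sheets on a cap have the same label. The labels of the three caps of $v$ are the three neighbours of $1$ in $T_v$.

**(T2)** If a sheet on $v$ has label $a$ and its mate lies on $v'$, then
$$B_n(T_v,a)=a\,B_n(T_{v'},1).$$

We allow $v'=v$. We make no assumption about cycles in the intersection pattern of the grope.

**Lemma 4.3.** *For every $n\ge0$, $N$ contains a trivalent grope with an $n$-typing.*

*Proof.* For $n=0$, apply Lemma 4.2 to the grope of Lemma 4.1, using the labels as colours. Choose any trees $T_v$ satisfying (T1). Condition (T2) is then automatic.

Suppose we have an $n$-typing. It persists under branch splitting if descendants inherit their trees. Colour each sheet by the set $B_{n+1}(T_{v'},1)$, where $v'$ is the branch containing its mate, and apply Lemma 4.2. Afterwards, all branches $v'$ met by a given cap have the same ball $B_{n+1}(T_{v'},1)$.

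Let $\mathbb F_a$ be the set of reduced words beginning with $a$. For each branch $v$ and each of its three labels $a$, choose a branch $v_a$ met by the cap of $v$ labelled $a$. Define

$$T'_v=\{1\}\cup\bigcup_a\bigl(aT_{v_a}\cap\mathbb F_a\bigr).$$

By (T1), $a^{-1}\in T_{v_a}$. It follows that $T'_v$ is a trivalent tree satisfying (T1). Applying (T2) in each of the three directions gives

$$B_{n+1}(T'_v,1)=B_{n+1}(T_v,1).\tag{4}$$

Now suppose that the cap of $v$ labelled $a$ meets $v'$. By (4) for $v'$, it suffices to prove

$$B_{n+1}(T'_v,a)=a\,B_{n+1}(T_{v'},1).\tag{5}$$

The two sides agree inside $\mathbb F_a$, by the definition of $T'_v$ and the equality $B_{n+1}(T_{v'},1)=B_{n+1}(T_{v_a},1)$.

By (4), the part of the left side outside $\mathbb F_a$ is $B_n(T_v,1)\setminus\mathbb F_a$. The part of the right side outside $\mathbb F_a$ is $aB_n(T_{v'},a^{-1})\setminus\mathbb F_a$. These agree by (T2) applied to the mate, which lies on $v'$ and has label $a^{-1}$.

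This proves (5), so the trees $T'_v$ form an $(n+1)$-typing. ∎

## 5. Proof of Theorem B

Apply Proposition 2.1 to $\varphi\colon\mathbb F=\pi_1N\to\Gamma$ and $F$. Choose $r$ such that the role function $\rho$ is $r$-local. The number $r$ is fixed before any splitting, and splitting does not enlarge the set $A$ of labels.

By Lemma 4.3, take a trivalent grope with an $r$-typing. Give each branch $v$ the role $\rho(T_v,1)$. Conditions (T1) and (T2), with locality, give the following.

$(\dagger)$ If the cap of $v$ labelled $a$ meets a branch $v'$, it does so in the cap of $v'$ labelled $a^{-1}$, and the role of $v'$ is $\rho(T_v,a)$.

### Step 1: choose the caps to keep

A branch whose role is a letter $a$ keeps its cap labelled $a$.

A branch with role $(w,i)$, where $w=a_1\cdots a_k$, keeps

- its *forward cap*, labelled $a_{i+1}$, if $i<k$;
- its *backward cap*, labelled $a_i^{-1}$, if $i>0$.

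These caps exist by (T1). When $0<i<k$ they are distinct, because $w$ is reduced.

**Claim.** *Every double point between kept caps joins the forward cap of a branch of role $(w,i-1)$ to the backward cap of a branch of role $(w,i)$, for some $w=a_1\cdots a_k$ and some $1\le i\le k$. Its label on the forward cap is $a_i$.*

Indeed, suppose that a kept cap of $v$, labelled $a$, meets a kept cap of $v'$. Consider the edge $\{1,a\}$ of $T_v$. By $(\dagger)$, each endpoint either points along this edge or lies on a chosen null path containing it. The endpoints cannot both point along it. So the edge belongs to a chosen null path, and the roles of $v$ and $v'$ are consecutive roles on that path. This proves the claim.

We say that such a double point has *class* $(w,i)$. We call its two sheets *forward* and *backward*, according to the caps on which they lie. Parallel copies inherit these names.

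### Step 2: discard the other caps

Perform the following contractions on all branches simultaneously.

- If a branch keeps one cap, contract the branch across that cap.
- If it keeps the cap on the base and one cap on the second stage, contract the second stage across its kept cap. The branch becomes a dual pair of caps on the base.
- If it keeps both caps on the second stage, contract the base across the capped second stage. The branch becomes two dual pairs of caps on the base.

The result is a capped surface, whose base may have double points. Call its dual pairs of caps *handles*. Each handle inherits a role $(w,i)$ with $0<i<|w|$, and has a forward cap and a backward cap.

Every double point is a copy of one described in the Claim. For a double point of class $(w,i)$, with $w=a_1\cdots a_k$, we therefore know the following.

- Its forward sheet has label $a_i$. This sheet lies on the base if $i=1$, and otherwise on the forward cap of a handle of role $(w,i-1)$.
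- Its backward sheet lies on the base if $i=k$, and otherwise on the backward cap of a handle of role $(w,i)$.

In particular, caps of handles belonging to different words do not meet.

### Step 3: remove the handles

Fix a word $w=a_1\cdots a_k$ that occurs. For $i=1,\dots,k-1$ in turn, we remove all handles of role $(w,i)$. We maintain the following statement.

$(I_i)$ No handle of role $(w,j)$ and no double point of class $(w,j)$ remains for $j<i$. Every double point of class $(w,i)$ has its forward sheet on the base, with label $a_1\cdots a_i$. Its backward sheet is located as in Step 2. Double points of class $(w,j)$ with $j>i$ are as in Step 2.

Statement $(I_1)$ holds by Step 2. Assume $(I_i)$, with $i<k$.

The backward caps of handles of role $(w,i)$ meet only the base. Their forward caps meet only backward caps of handles of role $(w,i+1)$, or only the base if $i+1=k$. So the caps of all handles of role $(w,i)$ are embedded and have pairwise disjoint interiors. We may therefore apply contraction with pushoff to all these handles, in disjoint neighbourhoods. In each case take $c$ to be the backward cap and $c'$ the forward cap.

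This removes all double points of classes $(w,i)$ and $(w,i+1)$. Each new double point joins a former forward sheet $p$ of class $(w,i)$ to a former backward sheet $q$ of class $(w,i+1)$. The sheet $p$ lies on the base, and the new label on that side is

$$\ell(p)\ell(q)^{-1}=(a_1\cdots a_i)\,(a_{i+1}^{-1})^{-1}=a_1\cdots a_{i+1}.$$

Declare the new double points to have class $(w,i+1)$, with the $p$ side forward. Then $(I_{i+1})$ holds. The handles and double points belonging to other words are unaffected.

By $(I_k)$, in the end no handle belonging to $w$ remains, and every double point belonging to $w$ has labels $w^{\pm1}$.

Do this for each of the finitely many words that occur. No handles remain, so the base is now an immersed disc with the original framed boundary. Each of its double point loops is $w^{\pm1}$, where $w$ is the word of a chosen null path. Hence $\varphi(w)=1$ and $|w|\le2|F|$.

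This proves Theorem B, and with it Theorem A and Corollary C. ∎

## 6. Comparison with collision rank

We recall the definition from [K2]. A *label set* is a finite symmetric subset of $\Gamma$ containing $1$. For label sets $U,V$, write $U\Rightarrow V$ if there is an $h$ with the following property. In every $U$-labelling of the edges of the complete rooted trivalent tree of height $h$, there are incomparable vertices $x,y$ with $p(x)p(y)^{-1}\in V$. Here $p(x)$ is the product of the labels from $x$ back to the root.

The group has *finite collision rank* if, for some $r$, every label set $U_0$ admits a chain $U_0\Rightarrow\cdots\Rightarrow U_r=\{1\}$. Krushkal shows that nonabelian free groups have infinite collision rank. The same holds for all nonamenable groups.

**Proposition 6.1.** *Groups of finite collision rank are amenable.*

*Proof.* Call a label set *large* if it supports a symmetric probability measure $\nu$ whose convolution operator on $\ell^2\Gamma$ has norm at most $10^{-4}$. The set $\{1\}$ is not large. By Kesten's criterion [Ke], a nonamenable group has a finitely supported symmetric probability measure of norm less than $1$. Taking a convolution power shows that it has a large label set. So it suffices to prove that if $U$ is large and $U\Rightarrow V$, then $V$ is large.

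Let $\nu$ witness that $U$ is large. Suppose that $\nu^{*n}(V)<100^{-n}$ for all $n\ge2$. Label the edges of the finite tree independently according to $\nu$. For each path $Q$ joining incomparable vertices $x,y$, let $E_Q$ be the event $p(x)p(y)^{-1}\in V$. Such a path has length $|Q|\ge2$, and

$$\Pr(E_Q)=\nu^{*|Q|}(V)<100^{-|Q|}.$$

The event $E_Q$ depends only on the labels along $Q$. Put $t_Q=50^{-|Q|}$. At most $k2^{k-1}$ paths of length $k$ contain a given edge. Taking the product over the other paths $Q'$ that share an edge with $Q$, we get

$$t_Q\prod_{Q'}(1-t_{Q'})\ \ge\ 50^{-|Q|}\Bigl(1-\sum_{k\ge2}k2^{k-1}50^{-k}\Bigr)^{|Q|}\ \ge\ 100^{-|Q|}.$$

By the Lovász local lemma [AS, Lemma 5.1.1], some labelling avoids all the events $E_Q$. This contradicts $U\Rightarrow V$.

Hence $\nu^{*n}(V)\ge100^{-n}$ for some $n\ge2$. The normalized restriction of $\nu^{*n}$ to $V$ is symmetric and is pointwise at most $100^n\nu^{*n}$. Its convolution operator therefore has norm at most $100^n10^{-4n}\le10^{-4}$. So $V$ is large. ∎

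We do not prove the converse of Theorem A. Granting the result of [O], the only groups whose goodness remains undecided are the nonamenable groups with no nonabelian free subgroup.

## References

[Ad] S. Adams, *Trees and amenable equivalence relations*, Ergodic Theory Dynam. Systems 10 (1990), 1–14.

[AS] N. Alon and J. Spencer, *The Probabilistic Method*, 4th ed., Wiley, 2016.

[BV] L. Bartholdi and B. Virág, *Amenability via random walks*, Duke Math. J. 130 (2005), 39–56.

[B+] S. Brandt et al., *A lower bound for the distributed Lovász local lemma*, Proc. STOC 2016, 479–488.

[ET] G. Elek and Á. Timár, *The almost finite–purely infinite dichotomy for minimal amenable ample groupoids*, arXiv:2610.06713.

[Fø] E. Følner, *On groups with full Banach mean value*, Math. Scand. 3 (1955), 243–254.

[F1] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982), 357–453.

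[F2] M. Freedman, *The disk theorem for four-dimensional manifolds*, Proc. ICM (Warsaw, 1983), 647–663.

[FGM] M. Freedman, L. Guth and E. Murphy, *Amenable groups and smooth topology of 4-manifolds*, arXiv:1503.05497.

[FQ] M. Freedman and F. Quinn, *Topology of 4-Manifolds*, Princeton University Press, 1990.

[FT] M. Freedman and P. Teichner, *4-manifold topology I: Subexponential groups*, Invent. Math. 122 (1995), 509–529; correction in the appendix to [KQ].

[GZ] R. Grigorchuk and A. Żuk, *On a torsion-free weakly branch group defined by a three state automaton*, Internat. J. Algebra Comput. 12 (2002), 223–246.

[JM] K. Juschenko and N. Monod, *Cantor systems, piecewise translations and simple amenable groups*, Ann. of Math. 178 (2013), 775–787.

[Ke] H. Kesten, *Full Banach mean values on countable groups*, Math. Scand. 7 (1959), 146–156.

[K1] V. Krushkal, *Exponential separation in 4-manifolds*, Geom. Topol. 4 (2000), 397–405.

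[K2] V. Krushkal, *4-manifold topology and collision rank of groups*, arXiv:2609.25198.

[KQ] V. Krushkal and F. Quinn, *Subexponential groups in 4-manifold topology*, Geom. Topol. 4 (2000), 407–430.

[O] OpenAI, *A boundary-only obstruction to four-dimensional disk embedding*, preprint, 24 September 2026, github.com/openai/math.

[PRT] M. Powell, A. Ray and P. Teichner, *The 4-dimensional disc embedding theorem and dual spheres*, arXiv:2006.05209.
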